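\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newenvironment{proof}{\noindent{\em Proof.}\ }{\hfill$\Box$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title{Fully non-linear approximation, Hausdorff measures and Tangencies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sprind\v zuk asked for a metric theory of Diophantine inequalities in which no integer variable occurs linearly. We prove the Khintchine--Groshev theorem and its Hausdorff measure version for the inequalities defined by an arbitrary smooth non-degenerate function. Two real parameters per inequality suffice, however many integer variables there are. The error function need not be monotonic, and all the variables may be taken to be prime. The source of these results is a divergence Borel--Cantelli lemma for neighborhoods of hypersurfaces. It involves no arithmetic, and an energy bound takes the place of quasi-independence. We prove it by removing the $\delta^{-\ve}$ loss from a consequence of Zahl's Kakeya-type inequality for plane curves.
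\end{abstract}

\section{Introduction}

Let $D,n\ge2$ and $m\ge1$ be integers, and let $|\cdot|$ denote the supremum norm of a vector and the Lebesgue measure of a set. Let $U\subset\R^n$ be open and let $T\subset\R^D$ be a closed box, whose points we write as $t=(u,v)\in\R^{D-1}\times\R$. Take a function $\Phi:T\times U\to\R$ such that $\Phi(t,x)$ and $\nabla_x\Phi(t,x)$ are continuous, and a function $\psi:\N\to[0,\infty)$ tending to zero. Put $e:=D-1+m$ and
$$
\cT:=\{(u,v_1,\dots,v_m)\in\R^e:\ (u,v_l)\in T \text{ for } 1\le l\le m\}.
$$
For each $q\in\N$ choose a set $\cA_q\subset\Z^e\cap q\cT$ of permitted numerators. Our subject is the set $W(\psi)$ of $X=(x_1,\dots,x_m)\in U^m$ for which
\begin{equation}\label{ineq}
\Big|\Phi\Big(\Big(\frac aq,\frac{p_l}q\Big),\,x_l\Big)\Big|<\psi(q)\qquad(1\le l\le m)
\end{equation}
has infinitely many solutions $q\in\N$, $(a,p_1,\dots,p_m)\in\cA_q$. Geometrically, $W(\psi)$ is a $\limsup$ set built from neighborhoods of the level sets
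$$
R_t:=\{x\in U:\Phi(t,x)=0\}
$$
with $t$ rational. The function $\Phi=x_1+u\cdot(x_2,\dots,x_n)-v$ leads to the classical theory of linear forms. The function $\Phi=x_1+u^2x_2-v^2$ leads to the small denominators $q^2x_1+a^2x_2-p^2$ of the wave equation.

\subsection{The known theory}

Sprind\v zuk \cite{Spr} raised the problem of building a metric theory for inequalities that are non-linear in every integer variable. Beresnevich and Velani \cite{BV} returned to this problem. They showed that slicing and the Mass Transference Principle convert a Lebesgue measure theorem into a Hausdorff measure theorem, and they applied this to the wave equation. Their method needs the Lebesgue theorem as input. The main sources of such theorems are the following.

\begin{description}
\item[Linear problems.] If $\Phi$ is affine in $t$, the geometry of numbers applies. It gives the Khintchine--Groshev theorem on non-degenerate manifolds for monotonic $\psi$ \cite{BKM,BBKM}.
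\item[Diagonal problems.] Here each power of an integer variable, save one, has its own free coefficient. Squares were treated by Beresnevich, Dodson, Kristensen and Levesley \cite{BDKL}, and other powers by Harrap, Hussain and Kristensen \cite{HHK}.
\item[Generic lattices.] Here a fixed function is composed with a random element of a large group such as ${\rm SL}_{D+1}(\R)$, and Rogers' formula applies. See Athreya and Margulis \cite{AM}, Kelmer and Yu \cite{KY}, and Kleinbock and Skenderi \cite{KS}.
\end{description}

In the two non-linear settings the number of real parameters grows with the number of integer variables. There is a geometric obstacle to doing with fewer. The hypersurfaces $R_t$ through a point depend on $D-1$ parameters, while their tangent planes depend on only $n-1$. So tangencies cannot be avoided when $D>n$, and tangent neighborhoods have large overlap. To control them directly one would have to count pairs of rational points extremely close to a hypersurface about which nothing is known.

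\subsection{The general metric theory}

Call a zero $(t_0,x_0)$ of $\Phi$, with $t_0$ interior to $T$, {\em non-degenerate} if
\begin{itemize}
\item $\Phi$ is $C^\infty$ near $(t_0,x_0)$, and $\partial_v\Phi\ne0$ and $\nabla_x\Phi\ne0$ there;
\item no non-trivial linear combination of $\partial_{t_1}\Phi(t_0,\cdot),\dots,\partial_{t_D}\Phi(t_0,\cdot)$, restricted to $R_{t_0}$, vanishes to infinite order at $x_0$.
\end{itemize}
For analytic $\Phi$, the second condition just says that every infinitesimal change of $t$ moves $R_t$ near $x_0$. Let $\Omega$ be the set of $X\in U^m$ for which there is $(u,v_1,\dots,v_m)\in\cT$ making each $((u,v_l),x_l)$ a non-degenerate zero. This set is open. Membership of $\Omega$ expresses solubility over the reals.

Let $\cA_q^*$ consist of the vectors in $\cA_q$ with $\gcd(q,a,p_l)=1$ for every $l$. We say that the numerators are {\em evenly spread} if there is $\ve_0>0$ such that, as $q\to\infty$ with $\psi(q)>0$, we have $\#\cA_q=q^{e-o(1)}$ and every cube of side $q^{-\ve_0}$ in $\cT$ contains $\asymp q^{-e\ve_0}\#\cA_q$ points of $q^{-1}\cA_q^*$. This holds if the numerators are unrestricted. It also holds if $q$ and all the numerators are prime up to sign (see \S\ref{apps}).

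\begin{theorem}\label{t1}
Let $f$ and $g:r\mapsto r^{-(n-1)m}f(r)$ be dimension functions, with $r^{-nm}f(r)$ monotonic, and let
$$
\Sigma:=\sum_{q=1}^\infty\#\cA_q\ g(\psi(q)).
$$
\begin{itemize}
\item[{\rm(i)}] If $\Sigma<\infty$ and $\nabla_x\Phi\ne0$ at every zero of $\Phi$, then $\cH^f(W(\psi))=0$.
\item[{\rm(ii)}] If $\Sigma=\infty$ and the numerators are evenly spread, then $\cH^f(B\cap W(\psi))=\cH^f(B)$ for every ball $B\subset\Omega$.
\end{itemize}
\end{theorem}

Lebesgue measure is the case $g(r)=r^m$. There is no relation between $D$ and $n$, no algebraic condition on $\Phi$ and no monotonicity condition on $\psi$. We give two illustrations.

\begin{corollary}\label{c1}
Let $(F_x)$ be an analytic family of real forms of degree $d$ in $D\ge2$ variables, with $x$ in a connected open subset of $\R^{n-1}$. Suppose that it contains $D$ algebraically independent forms. Let $U$ be the set of $(x,y)$ with $\min_{|t|\le1}F_x(t)<y<\max_{|t|\le1}F_x(t)$, and let $0\le\Psi(q)=o(q^d)$. Then
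$$
|F_x(a)-y\,q^d|<\Psi(q),\qquad a\in\Z^D,\quad |a|\le q,
$$
has infinitely many solutions for almost all or almost no $(x,y)\in U$, according as $\sum_q q^{D-d}\Psi(q)$ diverges or converges. For solutions with all variables prime up to sign, the series is $\sum_{q\ {\rm prime}}q^{D-d}\Psi(q)(\log q)^{-D}$. If $\Psi(q)=q^{-\tau}$ with $\tau>D+1-d$, the set of $(x,y)\in U$ with infinitely many solutions has dimension $n-1+\frac{D+1}{d+\tau}$.
\end{corollary}

For instance, this gives the exact rate at which the form $a_1^d+xa_2^d+\dots+x^{D-1}a_D^d-yq^d$ takes small values, for every $d$ and $D$ and almost all $(x,y)\in U\subset\R^2$.

The second illustration concerns resonances between any number of waves on a rectangular torus. For $a\in\R^2$ and $x\in(0,\infty)^2$ put $\omega_x(a):=(a_1^2x_1+a_2^2x_2)^{1/2}$.

\begin{corollary}\label{c2}
Let $h\ge1$ and $0\le\Psi(q)=o(q)$. Then
$$
|\omega_x(a^{(1)})+\dots+\omega_x(a^{(h)})-q|<\Psi(q)
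$$
has infinitely many solutions $a^{(i)}\in\Z^2$, $q\in\N$ for almost all or almost no $x$, according as $\sum_q q^{2h-1}\Psi(q)$ diverges or converges. If $\Psi(q)=q^{-\tau}$ with $\tau>2h$, the set of $x$ with infinitely many solutions has dimension $1+\frac{2h+1}{\tau+1}$.
\end{corollary}

Part (i) of Theorem \ref{t1} is a covering argument. Part (ii) comes from Theorem \ref{t2} in \S\ref{frame}, which applies to an {\em arbitrary} sequence of hypersurfaces in a family of finite type, with arbitrary widths.

The closest earlier results on the geometric side say that a set of curves of dimension greater than one fills a set of positive area. This is due to Wolff \cite{W} for circles and to Green, Harris, Ou, Ren and Tammen \cite{GHORT} for cinematic curves. Harris \cite{H} and Jeon and Oh \cite{JO} prove the analogue for restricted projections. Results of this kind correspond to taking $\delta^{-1-\ve}$ neighborhoods of width $\delta$. A Khintchine-type theorem must manage with $\delta^{-1}$ of them or fewer, and must combine arbitrarily many widths. In that range the Kakeya-type inequality of Zahl \cite{Z} loses a factor $\delta^{-\ve}$, and Besicovitch sets show that some loss is unavoidable. We show that under an energy bound the loss disappears once a small part of each neighborhood has been discarded.

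\medskip
{\em Remark.} Non-degeneracy cannot be omitted. Adjoining integer variables on which $\Phi$ does not depend changes $\Sigma$ but not $W(\psi)$. Our method also needs $n\ge2$. It does not settle Bourgain's problem \cite{Bou} on ternary forms with a single free coefficient.

\section{Preliminaries}

\subsection{Hausdorff measures, mass transference and slicing}

A dimension function is a continuous non-decreasing function $f:[0,\infty)\to[0,\infty)$ with $f(0)=0$. The measure $\cH^f(A)$ is the limit as $\rho\to0$ of the infimum of $\sum f(r_i)$ over countable covers of $A$ by balls of radii $r_i\le\rho$. We use two results of Beresnevich and Velani \cite{mtp,BV}.

\begin{lemma}[Mass Transference Principle]\label{mtp}
Let $g$ be a dimension function with $r^{-m}g(r)$ monotonic. Let $B(y_i,r_i)$ be balls in $\R^m$ with $r_i\to0$. If $\limsup B(y_i,g(r_i)^{1/m})$ has full Lebesgue measure in a ball $B$, then $\cH^g(B\cap\limsup B(y_i,r_i))=\cH^g(B)$.
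\end{lemma}

\begin{lemma}[Slicing]\label{slice}
Let $f$ and $g(r)=r^{-N}f(r)$ be dimension functions and let $A\subset\R^N\times\R^m$ be Borel. If $\cH^g\{y:(x,y)\in A\}=\infty$ for a set of $x$ of positive Lebesgue measure, then $\cH^f(A)=\infty$.
\end{lemma}

\subsection{Zahl's theorem}

The following is the polynomial case of the main estimate in \cite[\S1.4]{Z}.

\medskip
\noindent{\bf Theorem Z }{\it Fix $N\ge1$, $\ve>0$ and a bounded set of real polynomials of degree at most $N$. Let $\delta>0$ be sufficiently small. Let $F$ be a subset that has at most $R/\delta$ elements in each ball of $C^N[0,1]$ of radius $R\ge\delta$. Then
$$
\int_0^1\!\!\int_\R\#\{P\in F:|P(x)-y|<\delta\}^{1+1/N}\,dy\,dx\ \le\ \delta^{1-\ve}\,\#F.
$$}

\section{A Borel--Cantelli lemma for hypersurfaces}\label{frame}

\subsection{A general framework}

Let $T\subset\R^D$ now be any compact set, with $D\ge1$, and let $V\subset\R^{n-1}$ be a closed cube. A family $(\phi_t)_{t\in T}$ in $C^\infty(V)$ is of {\em finite type} if there are $k\ge1$ and positive constants $c_0,C_N$ such that
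\begin{equation}\label{type}
\|\phi_t-\phi_{t'}\|_{C^N}\le C_N|t-t'|,\qquad
\max_{|\alpha|\le k}|\partial^\alpha(\phi_t-\phi_{t'})(x)|\ge c_0|t-t'|
\end{equation}
for all $t,t'\in T$, $x\in V$ and $N\ge0$. Here $|\alpha|$ is the order of the multi-index $\alpha$.

Take $m$ such families $(\phi^l_t)_{t\in T_l}$, on cubes $V_l$. Take any sequence of points $t_i=(t_i^1,\dots,t_i^m)$ in $T_1\times\dots\times T_m$, and any widths $r_i\in(0,1]$ with $r_i\to0$. Define
$$
\Delta_i:=\prod_{l=1}^m\{(x,y)\in V_l\times\R:\ |y-\phi^l_{t_i^l}(x)|<r_i\},\qquad
\Lambda:=\limsup_{i\to\infty}\Delta_i,
$$
and
$$
\Pi_{ij}:=\prod_{l=1}^m\max\{|t_i^l-t_j^l|,\,r_i,\,r_j\},\qquad
S_N:=\sum_{i\le N}r_i^m,\qquad
\mu_N:=\frac1{S_N}\sum_{i\le N}r_i^m\,\delta_{t_i}.
$$
Finally, let $\Xi(t,x_1,\dots,x_m):=\big((x_l,\phi^l_{t^l}(x_l))\big)_{1\le l\le m}$.

\subsection{The main result}

\begin{theorem}\label{t2}
Suppose that $S_N\to\infty$ and that, for some $s>1$ and along some sequence of $N\to\infty$,
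\begin{equation}\label{energy}
\sum_{\substack{i,j\le N\\ i\ne j}}\frac{r_i^m\,r_j^m}{\Pi_{ij}^{\,s}}\ \ll\ S_N^2 .
\end{equation}
Let $\mu$ be a weak limit point of $\mu_N$ along this sequence, and let $\nu$ be the image under $\Xi$ of the product of $\mu$ with Lebesgue measure. Then $\nu$ is absolutely continuous, and $\nu$-almost every point lies in $\Lambda$. In particular, $\Lambda$ has positive Lebesgue measure.
\end{theorem}

{\em Remark.} The theorem is false for every $s<1$. Take $m=1$, $\phi_t\equiv t$ and $r_i=1/i$. Choose the $t_i$ independently according to a probability measure of finite $s$-energy on a compact null set $T\subset\R$. By Fatou's lemma, (\ref{energy}) holds almost surely along some sequence. However, $\Lambda\subset V\times T$ is null.

\section{Theorem \ref{t2} $\Longrightarrow$ Theorem \ref{t1}}

\subsection{The case of convergence}

Fix a closed cube $K\subset U$. By compactness and uniform continuity, there are $c>0$ and a finite subdivision of $K$ into cubes with the following property. If one of these cubes meets $\{|\Phi(t,\cdot)|<c\}$, then some partial derivative of $\Phi(t,\cdot)$ exceeds $c$ in modulus on all of it. Also, $\Phi(t,\cdot)$ is Lipschitz on $K$, uniformly in $t$. So for small $r$, the set $\{x\in K:|\Phi(t,x)|<r\}$ is covered by $O(r^{-(n-1)})$ balls of radius $r$.

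Hence, within a product of $m$ such cubes $K$, the points satisfying (\ref{ineq}) for a given large $q$ are covered by $O(\#\cA_q\,\psi(q)^{-(n-1)m})$ balls of radius $\psi(q)$. Summing $f$ of the radii over $q\ge Q$ gives at most a constant times a tail of $\Sigma$. Let $Q\to\infty$. \hfill$\Box$

\subsection{The case of divergence}

Fix $X_0\in\Omega$ and the corresponding $m$ non-degenerate zeros. Near the $l$-th zero, after permuting the coordinates of $\R^n$, the hypersurface $R_t$ is a graph $y=\phi^l_t(x)$. Moreover $|\Phi(t,(x,y))|\le C|y-\phi^l_t(x)|$ for some $C\ge1$.

On $R_t$ we have $\nabla_t\phi^l_t=-\nabla_t\Phi/\partial_y\Phi$. So non-degeneracy provides a $k$ for which the map sending $t$ to the $k$-jet of $\phi^l_t$ at the base point has injective differential. By continuity, (\ref{type}) holds on small cubes $T_l$ and $V_l$ about the base point. Let $\cT_0\subset\cT$ be a small cube about $(u,v_1,\dots,v_m)$. We embed it in $\prod T_l$ by putting $t^l=(u,v_l)$.

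Given numbers $\varrho_q\to0$, list the points of $\cT_0\cap q^{-1}\cA_q^*$ in order of increasing $q$, using only large $q$ with $\varrho_q>0$. Give these points the width $\varrho_q$, and call the resulting $\limsup$ set $\Lambda(\varrho)$. Near $X_0$ we have $\Lambda(\psi/C)\subset W(\psi)$.

\medskip
\noindent{\bf Claim.} {\it If $\varrho$ vanishes wherever $\psi$ does and $\sum\#\cA_q\,\varrho_q^m=\infty$, then $\Lambda(\varrho)$ has full Lebesgue measure near $X_0$.}
\medskip

Replacing $\varrho_q$ by $\min\{\varrho_q,(\#\cA_q)^{-1/m}\}$ preserves divergence. So we may assume that
\begin{equation}\label{small}
\varrho_q\le q^{-1-1/m+o(1)}.
\end{equation}
We check (\ref{energy}) for the list of all points with $q\le Q$. For this list $S_N\asymp\sum_{q\le Q}\#\cA_q\varrho_q^m$. The restriction to primitive points follows Gallagher \cite{G}.

Let $1<s<s_1<1+1/m$. Fix $q\ge q'$ and let $L$ be their least common multiple. First consider pairs of points $t,t'$, with denominators $q,q'$, such that $t^l\ne t'^l$ for every $l$. Their difference is $(z,y_1,\dots,y_m)/L$, where $z\in\Z^{D-1}$, $y_l\in\Z$ and $(z,y_l)\ne0$. Each difference occurs $O(\gcd(q,q')^e)$ times. Summing over the $y_l$ and then over $z$, we find that
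\begin{equation}\label{all}
\sum_{t,t'}\prod_l|t^l-t'^l|^{-s_1}\ \ll\ \gcd(q,q')^e\,L^{ms_1}\sum_{|z|\ll L}(1+|z|)^{m(1-s_1)}\ \ll\ (qq')^e .
\end{equation}
Now take the same sum with exponent $s$. By (\ref{all}), the terms in which some $|t^l-t'^l|$ is below $2q^{-\ve_0}$ contribute
$$
\ll q^{-\ve_0(s_1-s)}(qq')^e\ll\#\cA_q\,\#\cA_{q'}.
$$
For the other terms fix $t'$. As the numerators are evenly spread, the sum over $t$ is
$$
\ll\#\cA_q\int_{\cT}\prod_l|t^l-t'^l|^{-s}\,dt\ \ll\ \#\cA_q\int_{|u|\ll1}|u|^{m(1-s)}\,du\ \ll\ \#\cA_q.
$$
So all these pairs contribute $O(S_N^2)$ to (\ref{energy}).

There remain the pairs with $t^l=t'^l$ for exactly $h$ values of $l$, where $1\le h<m$. Primitivity forces $q=q'$ and $a=a'$. For each $q$ they contribute
$$
\ll\ \#\cA_q\,\varrho_q^m\cdot\varrho_q^{m-hs}\,q^{(m-h)s}.
$$
By (\ref{small}), this is $O(\#\cA_q\varrho_q^m)$ if $s$ is close enough to $1$. The total is $O(S_N)$, and (\ref{energy}) follows.

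Any limit measure $\mu$ dominates a positive multiple of Lebesgue measure on $\cT_0$. Since $\partial_v\phi^l\ne0$, the restriction of $\Xi$ to $\cT_0\times\prod V_l$ is a submersion near the base point. So near $X_0$ every $\nu$-null set is Lebesgue null, and Theorem \ref{t2} proves the Claim.

\medskip
The passage to $\cH^f$ is the slicing argument of \cite{BV}. If $r^{-nm}f(r)\to0$ as $r\to0$, then $\cH^f(B)=0$ and there is nothing to prove. If the limit is positive and finite, then $\cH^f$ is a multiple of Lebesgue measure, and we apply the Claim with $\varrho=\psi/C$ at each $X_0\in B$.

If the limit is infinite, then $g(r/C)\ge C^{-m}g(r)$. So the Claim applies to $\varrho=g(\psi/C)^{1/m}$, and $\Lambda(\varrho)$ has full measure in some cube inside $B$. Fix all coordinates except $y_1,\dots,y_m$. The slices of the sets $\Delta_i$ are balls in $\R^m$. By Fubini's theorem and Lemma \ref{mtp}, almost every slice of the cube meets $\Lambda(\psi/C)$ in a set of infinite $\cH^g$-measure. Lemma \ref{slice} gives $\cH^f(B\cap W(\psi))=\infty$. \hfill$\Box$

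\section{Proof of Theorem \ref{t2}}

The aim is to show that the normalized counting functions of the sets $\Delta_i$ are uniformly integrable. We first show that, at coarse scales, few of the curves through a typical point share a direction (\S\ref{sangle}). This yields a power saving for tangencies at the scale of the widths themselves (\S\ref{stang}). The savings can then be summed over all widths and all angles (\S\ref{sover}).

\subsection{Preliminaries}

By rescaling the parameter sets and decreasing $s$, we may assume that each $T_l$ has diameter at most $1$ and that $1<s\le2$. Until \S\ref{send} we take $n=2$ and $V_l=[0,1]$. Until \S\ref{sui} we work with a single family $(\phi_t)_{t\in T}$. Put
$$
\beta:=\tfrac12(1+1/s),\qquad\text{so that}\quad\beta<1<\beta s.
$$

Consider a finite set of indices $i$ with points $t_i\in T$, not necessarily distinct. Write $\phi_i:=\phi_{t_i}$ and $\phi_{ij}:=\phi_j-\phi_i$, and let
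$$
\cB(i,x;\rho,\theta):=\{j:\ |\phi_{ij}(x)|\le\rho,\ |\phi_{ij}'(x)|\le\theta\}.
$$
Let $\sigma=(\sigma_i)$ be a measure on the indices, with total mass $\|\sigma\|$. For $B\subset\R^D$ we write $\sigma(B)$ for $\sigma\{i:t_i\in B\}$. Sets of pairs $(i,x)$ are measured by the product of $\sigma$ with Lebesgue measure.

A statement about $(i,x)$ holds {\em $\rho$-typically} if it fails on a set of measure $O(\rho^\gamma\|\sigma\|)$ for some $\gamma>0$. Here $\gamma$ and the implied constants may depend on the family and on fixed exponents and constants in the hypotheses. They never depend on the points $t_i$, the measure $\sigma$ or the scales. Such a statement is trivial unless $\rho$ is small.

For every interval $J\subset[0,1]$ we have
\begin{equation}\label{remez}
\sup_J|\phi_{ij}|\gg|J|^k\,|t_i-t_j|.
\end{equation}
Indeed, by (\ref{type}) the Taylor polynomial of degree $k$ at a point of $J$ satisfies this bound, and the remainder is $O(|J|^{k+1}|t_i-t_j|)$. This proves (\ref{remez}) for short intervals, and hence for all.

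The next lemma is the form in which we use Theorem Z. It is proved in the Appendix.

\begin{lemma}\label{mult}
Fix $\ve,\omega>0$, and let $A>0$ and $0<\rho\le1$. Consider the inequality
\begin{equation}\label{m}
\sigma\{j:|\phi_{ij}(x)|\le2\rho\}\le A\rho^{1-\ve}.
\end{equation}
\begin{itemize}
\item[{\rm(a)}] Let $J\subset[0,1]$ be an interval with $|J|\le\rho^\omega$. Suppose that $\sigma\{j:\sup_J|\phi_{ij}|\le R\}\le AR$ for all $i$ and all $R\ge\rho$. Then the pairs $(i,x)$ with $x\in J$ that violate (\ref{m}) have measure $O(\rho^\gamma|J|\,\|\sigma\|)$ for some $\gamma>0$.
\item[{\rm(b)}] If $\sigma(B(t,R))\le AR$ for all $t$ and all $R\ge\rho$, then (\ref{m}) holds $\rho$-typically.
\end{itemize}
Both statements are uniform in $A$.
\end{lemma}

\begin{lemma}\label{sub}
Suppose that $|t_i-t_j|/\rho$ is sufficiently large. Let $I$ be a component of $\{x\in[0,1]:|\phi_{ij}(x)|\le\rho\}$ containing a point where $|\phi_{ij}|\le\rho/2$. Then $|I|^k\ll\rho/|t_i-t_j|$, and for $\lambda>0$,
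$$
|\{x\in I:|\phi'_{ij}|\le\rho\}|\ll|I|^{1/k}\,|I|,\qquad
|\{x\in I:|\phi_{ij}|\le\lambda\rho\}|\ll(\lambda+|I|)^{1/k}\,|I|.
$$
\end{lemma}

\begin{proof}
The first bound is (\ref{remez}). In particular $I\ne[0,1]$, so $|\phi_{ij}|=\rho$ at an endpoint of $I$. Let $\chi$ be the function $\phi_{ij}/\rho$ with $I$ rescaled to $[0,1]$. Then $\sup|\chi|=1$ and $\sup|\chi'|\ge1/2$, while
$$
|\chi^{(k+1)}|\ll|t_i-t_j|\,|I|^{k+1}/\rho\ll|I|.
$$
So $\chi$ is within $O(|I|)$ in $C^1$ of a polynomial $P$ of degree at most $k$, and $\sup|P|,\sup|P'|\gg1$. A polynomial of degree at most $k$ with supremum $\gg1$ on $[0,1]$ is at most $\lambda$ in modulus on a subset of measure $O(\lambda^{1/k})$. Apply this to $P'$ and to $P$, noting that $|\phi'_{ij}|\le\rho$ means $|\chi'|\le|I|$.
\end{proof}

\begin{lemma}\label{cov}
{\rm(a)} For each measurable $E\subset[0,1]$ there is a Borel set $E^*$ with $|E^*|\ll|E|$ and the following property. If $Z$ is covered by disjoint intervals $I\subset Y\subset[0,1]$ of positive length, each with $|Z\cap I|\le\lambda|I|$, then $|Z\setminus E^*|\le2\lambda|Y\setminus E|$.

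{\rm(b)} Fix $\rho$ and $\theta$, and declare a measurable set of pairs $(j,x)$ to be bad. Consider the pairs $(i,x)$ for which more than half the mass of $\cB(i,x;\rho,\theta)$ comes from $j$ with $(j,x)$ bad. Their measure is at most $8$ times that of the bad pairs.
\end{lemma}

\begin{proof}
(a) Let $E^*$ be the union of all intervals $I$ with $|I\cap E|>|I|/2$. The Hardy--Littlewood inequality gives $|E^*|\ll|E|$. An interval not contained in $E^*$ has $|I|\le2|I\setminus E|$. Sum over the given intervals.

(b) Fix $x$ and write $\cB(i)$ for $\cB(i,x;\rho,\theta)$. The relation $j\in\cB(i)$ is symmetric. The signs of $\phi_{ji}(x)$ and $\phi'_{ji}(x)$ divide $\cB(j)$ into four parts, and each part lies in $\cB(i)$ for each of its members $i$. Hence $\sum_{i\in\cB(j)}\sigma_i/\sigma(\cB(i))\le4$. Multiply by $\sigma_j$, sum over the bad $j$ and integrate in $x$.
\end{proof}

Part (a) lets us compare a sublevel set with a larger one on which overlaps are under control. This is in the spirit of Sprind\v zuk's method of essential domains.

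\subsection{Directions at coarse scales}\label{sangle}

\begin{lemma}\label{angle}
There is $c\in(0,1)$, depending only on $k$, $s$ and $D$, with the following property. Fix $M\ge1$. Suppose that $\theta^M\le\rho\le\theta\le1$ and that $\sigma(B(t,R))\ll R^s$ for all $t$ and all $R\ge\rho$. Then $\theta$-typically
$$
\sigma(\cB(i,x;\rho,\theta))\ll\rho\,\theta^c.
$$
\end{lemma}

\begin{proof}
{\em Step 1.} Put $b_1:=(1-\beta)/(3k^2)$ and $c_1:=\min\{b_1,\beta s-1\}$. We show that for $r\ge\rho$,
\begin{equation}\label{step1}
\sigma(\cB(i,x;r,r))\ll r^{1+c_1}\qquad\text{$r$-typically}.
\end{equation}
The indices $j$ with $|t_i-t_j|\le r^\beta$ have mass $O(r^{\beta s})$, which is acceptable. Call the other indices far from $i$, and put
$$
Z_{ij}:=\{|\phi_{ij}|\le r,\ |\phi'_{ij}|\le r\},\qquad Y_{ij}:=\{|\phi_{ij}|\le2r\}.
$$
If $j$ is far, then by Lemma \ref{sub} the set $Z_{ij}$ occupies a proportion $O(r^{3b_1})$ of each component of $Y_{ij}$ that it meets. Let $E_i$ be the set of $x$ with $\sigma\{j:x\in Y_{ij}\}>r^{1-b_1}$. By Lemma \ref{mult}(b), $r$-typically $x\notin E_i$, and so $r$-typically $x\notin E_i^*$. Lemma \ref{cov}(a) gives
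$$
\sum_{j\ \rm far}\sigma_j|Z_{ij}\setminus E_i^*|\ \ll\ r^{3b_1}\sum_j\sigma_j|Y_{ij}\setminus E_i|\ \le\ r^{1+2b_1}.
$$
Now (\ref{step1}) follows from Markov's inequality.

\smallskip
{\em Step 2.} Put $R_0:=\theta^{(s-1)/(2D)}\ge\theta$. Consider the cubes of the nested grids in $\R^D$ with sides $\rho,2\rho,4\rho,\dots$ not exceeding $R_0$. Define the density of a cube $Q$ of side $r$ to be $\sigma(Q)/r$. For each $j$ choose a cube $Q_j\ni t_j$ of greatest density. We divide the indices into classes.
\begin{itemize}
\item The $j$ for which $Q_j$ has side at most $\theta$ form one class. Put $A:=\theta^{(s-1)/2}$.
\item For each cube $Q$ of side $r>\theta$, the $j$ with $Q_j=Q$ form a class. Put $A:=\sigma(Q)/r$.
\end{itemize}
The restriction $\sigma'$ of $\sigma$ to any class satisfies $\sigma'(B(t,R))\ll AR$ for $R\ge\rho$. For the class of a cube $Q$, this follows from maximality when $R\le r$ and is trivial when $R>r$. For the first class, note that each of our cubes containing one of its points has density $O(\theta^{s-1})$, and that $O(R_0^{-D})$ of the largest cubes cover $T$.

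Let $C$ be a large constant. Call $(j,x)$ good if
\begin{equation}\label{good}
\sigma'\{j':|\phi_{jj'}(x)|\le2\rho\}\ll A\rho^{1-\ve}
\end{equation}
for the class of $j$, and if the bound (\ref{step1}) holds for $(j,x)$ at the scale $Cr$ for every grid side $r\in(\theta,R_0]$. By Lemma \ref{mult}(b), summed over the classes, and by Step 1, summed over $r$, a pair is $\theta$-typically good.

Let $(i,x)$ be good and write $\cB=\cB(i,x;\rho,\theta)$. Suppose that a class contains some $j\in\cB$ with $(j,x)$ good. By (\ref{good}), that class contributes $O(A\rho^{1-\ve})$ to $\sigma(\cB)$. Next, if the class of a cube $Q$ of side $r$ meets $\cB$, then all $j$ with $t_j\in Q$ lie in $\cB(i,x;Cr,Cr)$. So the numbers $A=\sigma(Q)/r$ for these cubes of side $r$ have sum $O(r^{c_1})$. Altogether,
$$
\sigma\{j\in\cB:(j,x)\text{ good}\}\ \ll\ \rho^{1-\ve}\big(\theta^{(s-1)/2}+R_0^{c_1}\big)\ \ll\ \rho^{1-\ve}\theta^{2c},
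$$
where $c:=c_1(s-1)/(4D)$. Take $\ve=c/M$ and apply Lemma \ref{cov}(b).
\end{proof}

\subsection{Tangencies at the critical scale}\label{stang}

We now allow atoms as large as the width $\delta$. Lemma \ref{angle} does not apply at that scale.

\begin{lemma}\label{tang}
There are $\eta\in(0,1/13]$ and $b>0$ with the following property. Let $\delta$ be small, and suppose that $\sigma(B(t,R))\ll\delta+R^s$ for all $t$ and all $R\ge\delta$. Then there are sets $X_i\subset[0,1]$ such that $\delta$-typically $x\notin X_i$, and such that for every $i$,
$$
\sum_{j:\,|t_i-t_j|>\delta^\beta}\sigma_j\,\big|\{x\notin X_i:\ |\phi_{ij}(x)|\le2\delta,\ |\phi'_{ij}(x)|\le\tfrac12\delta^\eta\}\big|\ \ll\ \delta^{1+b}.
$$
\end{lemma}

\begin{proof}
With $c$ as in Lemma \ref{angle}, put
$$
M:=\frac{ks+1}{s-1},\qquad
\eta:=\min\Big\{\frac1{Ms},\frac{1-\beta}{4k},\frac1{13}\Big\},\qquad
b:=\frac{\eta c}{2k},\qquad
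\theta:=\delta^\eta,\qquad\rho:=\delta\theta^{-c}.
$$
Although $\rho$ exceeds $\delta$ by a power, we claim that
\begin{equation}\label{thick}
\sigma(\cB(i,x;\rho,\theta))\ll\delta^{1-b}\qquad\text{$\delta$-typically}.
\end{equation}

Since $\delta\le\theta^{Ms}$, Lemma \ref{angle} applies at the scales $(\theta^M,\theta)$. Divide $[0,1]$ into equal intervals $J$ with $\theta/2\le|J|\le\theta$. In each $J$ choose a point $x_J$ at which the mass of the indices exceptional for that lemma is at most its average over $J$. Sort the other indices into classes, according to which interval $[h\theta,(h+1)\theta)$, $h\in\Z$, contains $\phi_j'(x_J)$. If $\sigma'$ is the restriction of $\sigma$ to a class, then
\begin{equation}\label{kt}
\sigma'\{j:\sup_J|\phi_{ij}|\le R\}\ll R\,\theta^c\qquad(R\ge\rho).
\end{equation}
To see this for $R\ge\theta^M$, note that the members of the class with $\phi_j(x_J)$ in a given interval of length $\theta^M$ have mass $O(\theta^{M+c})$. For $\rho\le R<\theta^M$, the left side of (\ref{kt}) is
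$$
\ll\delta+(R\theta^{-k})^s\le R\theta^c+R\theta,
$$
by (\ref{remez}) and the choice of $M$ and $\rho$.

For $x\in J$, call $(j,x)$ good if $j$ lies in one of the classes for $J$ and $\sigma'\{j':|\phi_{jj'}(x)|\le2\rho\}\ll\theta^c\rho^{1-b}$ for that class. By (\ref{kt}), Lemma \ref{mult}(a) and the choice of the $x_J$, a pair is $\delta$-typically good. For any $i$, the set $\cB(i,x;\rho,\theta)$ meets only $O(1)$ classes, because second derivatives are bounded. So its good members have mass $\ll\theta^c\rho^{1-b}\le\delta^{1-b}$. Lemma \ref{cov}(b) now gives (\ref{thick}).

Let $E_i$ be the set of $x$ for which the bound in (\ref{thick}) fails, and put $X_i:=E_i^*$. Suppose that $|t_i-t_j|>\delta^\beta$, and put
$$
Z_{ij}:=\{|\phi_{ij}|\le2\delta,\ |\phi'_{ij}|\le\theta/2\},\qquad
Y_{ij}:=\{|\phi_{ij}|\le\rho,\ |\phi'_{ij}|\le\theta\}.
$$
Let $I$ be a component of $\{|\phi_{ij}|\le\rho\}$ that meets $Z_{ij}$. We have $\rho/|t_i-t_j|\le\delta^{(1-\beta)/2}\le\theta^{2k}$. So Lemma \ref{sub} gives $|I|\ll\theta^2$, whence $I\subset Y_{ij}$. The same lemma gives $|Z_{ij}\cap I|\ll\theta^{c/k}|I|$. By Lemma \ref{cov}(a), the sum to be estimated is
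$$
\ll\theta^{c/k}\sum_j\sigma_j|Y_{ij}\setminus E_i|\ \ll\ \delta^{2b}\,\delta^{1-b},
$$
as required.
\end{proof}

\subsection{The overlap estimate}\label{sover}

Given widths $r_i\in(0,1]$, weights $w_i>0$ and sets $G_i\subset[0,1]$, put $d_{ij}:=\max\{|t_i-t_j|,r_i,r_j\}$ and
\begin{equation}\label{h}
h_i(x,y):=\frac{w_i}{2r_i}\ {\bf 1}\{x\in G_i,\ |y-\phi_i(x)|<r_i\}.
\end{equation}

\begin{proposition}\label{p1}
There are $\kappa,C>0$, depending only on the family and on $s$, with the following property. Suppose that for every $i$,
$$
w_i\le r_i^{1-\kappa}\qquad\text{and}\qquad\sum_{j\ne i}w_j\,d_{ij}^{-s}\le1.
$$
Then for each $\tau\in(0,1)$ there are Borel sets $G_i\subset[0,1]$ such that
$$
\sum_iw_i(1-|G_i|)\le\tau\sum_iw_i\qquad\text{and}\qquad
\sum_{i\ne j}\int h_ih_j\ll\tau^{-C}\sum_iw_i.
$$
\end{proposition}

\begin{proof}
Take $\kappa:=b/2<1/2$. For $r_i\le r_j$ we have $\int h_ih_j\le w_iw_jr_j^{-1}|\{x\in G_i:|\phi_{ij}(x)|\le2r_j\}|$. So we fix $i$ and estimate
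\begin{equation}\label{row}
\sum_{j\ne i,\ r_j\ge r_i}\frac{w_j}{r_j}\,\big|\{x\in G_i:|\phi_{ij}(x)|\le2r_j\}\big|.
\end{equation}
Note that $\sum_{j\ne i}w_j\le1$. Let $\sigma^\delta$ be the measure with weights $w_j$ on the indices with $r_j\le\delta$. The hypotheses give
\begin{equation}\label{fr}
\sigma^\delta(B(t,R))\le\delta^{1-\kappa}+(2R)^s\qquad(R\ge\delta).
\end{equation}
Let $\delta_0$ be a small power of $1/2$. Below, $\delta$ and $\alpha$ run through the powers of $1/2$ not exceeding $\delta_0$. We split (\ref{row}) into three parts.

\smallskip
{\em Large widths or large angles.} The $j$ with $r_j>\delta_0$ contribute at most $\delta_0^{-1}$. Next, divide $[0,1]$ into $O(1/\delta_0)$ intervals on which $\phi'_{ij}$ varies by at most $\delta_0/2$. This shows that $|\{|\phi_{ij}|\le2r_j,\ |\phi'_{ij}|>\delta_0\}|\ll r_j\delta_0^{-2}$. So the points with $|\phi'_{ij}(x)|>\delta_0$ contribute $O(\delta_0^{-2})$.

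\smallskip
{\em Tangencies.} Consider the $j$ with $\delta/2<r_j\le\delta$ and the $x$ with $|\phi'_{ij}(x)|\le\delta^\eta/2$. Those $j\ne i$ with $|t_i-t_j|\le\delta^\beta$ have $d_{ij}\le\delta^\beta$, and so have total weight at most $\delta^{\beta s}$. For the others, apply Lemma \ref{tang} to $\delta^\kappa\sigma^\delta$, as (\ref{fr}) permits, and remove $X_i$ from $G_i$. The contribution is $O(\delta^{\beta s-1}+\delta^{b-\kappa})$. Its sum over $\delta$ is $O(1)$.

\smallskip
{\em Intermediate angles.} In the remaining terms, $\alpha/2<|\phi'_{ij}(x)|\le\alpha$ for some $\alpha$, and $r_i\le r_j\le(2\alpha)^{1/\eta}\le\alpha^{12}$. Fix $\alpha$. We treat all these $j$ together, whatever their widths. By (\ref{fr}), Lemma \ref{angle} applies to $\sigma=\sigma^{\alpha^{12}}$ with $(\rho,\theta)=(\alpha^3,2\alpha)$ and $M=4$. Let $E_i$ be the set of $x$ for which $(i,x)$ is exceptional there, and remove $E_i^*$ from $G_i$. Put
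$$
Z_{ij}:=\{|\phi_{ij}|\le2r_j,\ \alpha/2<|\phi'_{ij}|\le\alpha\},\qquad
Y_{ij}:=\{|\phi_{ij}|\le\alpha^3,\ |\phi'_{ij}|\le2\alpha\}.
$$
Within a small constant multiple of $\alpha$ of a point of $Z_{ij}$, we have $\alpha/4\le|\phi'_{ij}|\le2\alpha$. Hence each component $I$ of $\{|\phi_{ij}|\le\alpha^3\}$ that meets $Z_{ij}$ lies in $Y_{ij}$ and has length $\asymp\alpha^2$. Moreover $|Z_{ij}\cap I|\ll r_j/\alpha\ll r_j\alpha^{-3}|I|$. By Lemma \ref{cov}(a), the contribution to (\ref{row}) is
$$
\ll\alpha^{-3}\sum_{j:\,r_j\le\alpha^{12}}w_j\,|Y_{ij}\setminus E_i|\ \ll\ \alpha^c.
$$
Its sum over $\alpha$ is $O(1)$.

\smallskip
Let $G_i$ be what is left of $[0,1]$. Then (\ref{row}) is $O(\delta_0^{-2})$ for every $i$. Summing the removed measure over $\delta$ and $\alpha$ gives $\sum w_i(1-|G_i|)\ll\delta_0^\gamma\sum w_i$ for some $\gamma>0$. Choose $\delta_0$ comparable to a small constant multiple of $\tau^{1/\gamma}$.
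\end{proof}

\subsection{Uniform integrability}\label{sui}

We return to $m$ families, still with $n=2$.

\begin{proposition}\label{p2}
Fix the families, $s\in(1,2]$ and $E\ge1$. Consider all finite systems of points $t_i\in\prod T_l$, widths $r_i\in(0,1]$ and weights $w_i>0$ with
$$
w_i\le r_i^m,\qquad\sum_iw_i\le E,\qquad\sum_{i\ne j}w_iw_j\Pi_{ij}^{-s}\le E.
$$
Put $H:=\sum_iw_i(2r_i)^{-m}{\bf 1}_{\Delta_i}$. Then $\int(H-L)_+\to0$ as $L\to\infty$, uniformly over these systems.
\end{proposition}

\begin{proof}
We use induction on $m$. Let $\tau\in(0,1)$ and $K:=E/\tau$. After discarding indices of total weight at most $\tau$, we have $\sum_{j\ne i}w_j\Pi_{ij}^{-s}\le K$ for all $i$. Write $\Pi_{ij}=d_{ij}\Pi'_{ij}$, where $d_{ij}$ is the factor with $l=1$. Take $\kappa$ and $C$ from Proposition \ref{p1} for the first family, and put
$$
s':=\min\{s,1+\kappa/m\},\qquad s'':=(1+s')/2,\qquad\ve:=(s'-s'')/(2C).
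$$

Let $d_2,\dots,d_m\le1$ be powers of $1/2$, with product $P$. Cover $T_2\times\dots\times T_m$ by boundedly overlapping boxes with sides $2d_l$, so that any two points at distances at most $d_l$ in each factor lie in a common box. Assign to a box the indices $i$ for which $(t_i^2,\dots,t_i^m)$ lies in it and $r_i\le d_l$ for all $l\ge2$. If $m=1$, then $P=1$ and there is one box, to which all indices are assigned.

For indices in one box we have $\Pi'_{ij}\le2^mP$ and $P\ge r_i^{m-1}$. It follows that the weights $w_i/(2^{ms}KP^{s'})$ and the points $t_i^1$ satisfy both hypotheses of Proposition \ref{p1}. Apply it with $\tau P^\ve$ in place of $\tau$. Do this for every box and every $(d_2,\dots,d_m)$, and let $G_i$ be the intersection of all the sets obtained for $i$. As $\sum P^\ve$ converges,
$$
\sum_iw_i(1-|G_i|)\ll\tau,
$$
with a constant independent of $\tau$.

Define $h_i$ by (\ref{h}), using the first family and the original weights. For given $(d_l)$, the pairs $i\ne j$ assigned to a common box satisfy $\sum\int h_ih_j\ll_\tau P^{s'-C\ve}$. Every pair is assigned to a common box with $P\le2^m\Pi'_{ij}$. Summing over $(d_l)$ gives
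\begin{equation}\label{slen}
\int\sum_{i\ne j}h_ih_j\,(\Pi'_{ij})^{-s''}\ll_\tau1,\qquad\text{and so}\qquad\int\Big(\sum_ih_i\Big)^2\ll_\tau1.
\end{equation}
The second bound uses $\int h_i^2\le w_i^2/r_i\le w_i$.

If $m=1$, then $0\le\sum h_i\le H$ and $\int(H-\sum h_i)\ll\tau$. So $\int(H-L)_+\le O(\tau)+O_\tau(1/L)$, which suffices.

Suppose that $m\ge2$. Apart from a non-negative function of integral $O(\tau)$, the slice of $H$ over a point $z$ of the first factor is the analogous function for the other $m-1$ families, with weights $h_i(z)\le r_i^{m-1}$. Let $Z$ be the set of $z$ at which $\sum h_i$ or the first integrand in (\ref{slen}) exceeds a large number $E'$. Then $|Z|\ll_\tau1/E'$. By the Cauchy--Schwarz inequality, we can fix $E'$, independently of the system, so that $\int_Z\sum h_i\le\tau$. For $z\notin Z$ the induction hypothesis applies with $s''$ and $E'$. Since $z$ ranges over a fixed bounded set, $\int(H-L)_+\ll\tau$ for all large $L$, uniformly.
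\end{proof}

\subsection{Completion of the proof}\label{send}

Suppose first that $n=2$. For large $N$ in the given sequence, let $H_N$ be the function of Proposition \ref{p2} with $w_i=r_i^m/S_N$ for $i\le N$. Pass to a subsequence along which $\mu_N\to\mu$. Since $r_i\to0$ and $S_N\to\infty$, the measures with densities $H_N$ converge weakly to $\nu$.

By Proposition \ref{p2} and the Dunford--Pettis theorem, $\nu$ is absolutely continuous and $\int_AH_N\to\nu(A)$ for every Borel set $A$. If $A$ is the complement of $\bigcup_{i>i_0}\Delta_i$, then $\int_AH_N\le S_{i_0}/S_N\to0$. Thus $\nu(A)=0$ for every $i_0$, as required.

\medskip
For $n>2$ we fiber by curves, using the monomial substitution of the fibering lemma in \cite{B}. Let $k$ serve for all $m$ families. Put $K:=k+1$ and
$$
\zeta(\xi):=\big(\xi^{K^n+K},\ \xi^{K^n+K^2},\ \dots,\ \xi^{K^n+K^{n-1}}\big).
$$
Under $x=\zeta(\xi)$, distinct monomials of degree at most $k$ become distinct powers of $\xi$ with exponents below $K^{n+1}$. Monomials of higher degree become powers with exponents at least $K^{n+1}$. So the Taylor coefficients of $\phi(z+\zeta(\xi))$ at $\xi=0$ of order below $K^{n+1}$ include all those of $\phi$ at $z$ of order at most $k$. Take closed cubes $V_l'$ interior to $V_l$. By (\ref{type}), there is $\xi_0>0$ such that the family $\xi\mapsto\phi^l_t(z_l+\zeta(\xi))$ is of finite type on $[0,\xi_0]$ for every $z_l\in V'_l$.

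It suffices to show that $\nu(A)=0$ whenever $A$ is Borel and $|A\cap\Lambda|=0$. For $z\in\prod V'_l$, consider the map $(\xi_l,y_l)_l\mapsto(z_l+\zeta(\xi_l),y_l)_l$. It pulls $\Lambda$ back to the $\limsup$ set of these planar families. By Fubini's theorem, it pulls $A\cap\Lambda$ back to a null set for almost every $z$. For such $z$, the case $n=2$ shows that
$$
\Xi\big(t,z_1+\zeta(\xi_1),\dots,z_m+\zeta(\xi_m)\big)\notin A
$$
for $\mu$-almost all $t$ and almost all $(\xi_l)$. By Fubini's theorem again, there are arbitrarily small $(\xi_l)$ for which this holds for almost all $(t,z)$. Letting $V'_l$ exhaust the interior of $V_l$ gives $\nu(A)=0$. \hfill$\Box$

\section{The applications}\label{apps}

\subsection{Evenly spread numerators}

For unrestricted numerators, consider a cube of side $q^{1/2}$ in $\R^e$. By M\"obius inversion, it contains $\lambda_qq^{e/2}+O(q^{(e-1)/2+\ve})$ integer vectors with $\gcd(q,a,p_l)=1$ for all $l$. Here $\lambda_q$ is a product over the primes $\ell\mid q$ of factors at least $\max\{1-1/\ell,\,1-m/\ell^2\}$. So $\lambda_q\asymp1$, and we may take $\ve_0=1/2$.

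For primes, Huxley's theorem \cite{Hux} gives the prime number theorem in intervals $[y,y+h]$ with $y^{7/12+\ve}\le h\le y$. Hence every interval of length $q^{2/3}$ within $O(q)$ of the origin contains $\asymp q^{2/3}/\log q$ integers that are prime up to sign. When $q$ is prime, coprimality can fail only if the entries of $a$ are $\pm q$. So we may take $\ve_0=1/3$.

\subsection{Proof of Corollary \ref{c1}}

Take $m=1$, $T=[-1,1]^D$, $\Phi=F_x(t)-y$ and $\psi(q)=\Psi(q)/q^d$. Then $\partial_y\Phi=-1$. The Jacobian determinant $J(t)$ of $D$ algebraically independent members of the family is a non-zero polynomial. Suppose that $\xi\cdot\nabla_tF_x(t)$ vanishes to infinite order at some $x$. By analyticity it vanishes for all $x$, and so $\xi=0$ if $J(t)\ne0$. Thus an interior zero of $\Phi$ is non-degenerate whenever $J(t)\,\partial_vF_x(t)\ne0$.

For almost every $x$, the product $J\,\partial_vF_x$ is a non-zero polynomial in $t$. It then has a common factor with $F_x-y$ for only finitely many $y$. For any other $y$ with $(x,y)\in U$, the set $\{F_x=y\}$ separates the open cube and so has dimension $D-1$. It therefore cannot lie in the zero set of $J\,\partial_vF_x$. So $\Omega$ has full measure in $U$, and Theorem \ref{t1} gives all the assertions. \hfill$\Box$

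\subsection{Proof of Corollary \ref{c2}}

Take $m=1$, $D=2h$, $\Phi=\sum_i\omega_x(t^{(i)})-1$ and $\psi(q)=\Psi(q)/q$. Let $U$ be relatively compact in $(0,\infty)^2$, and let $T$ be a cube so large that it imposes no restriction for large $q$. Both $\Phi$ and $\nabla_x\Phi$ are continuous. By Euler's identity, $x\cdot\nabla_x\Phi=1/2$ at every zero.

Given $x$, choose a zero $t$ with positive coordinates for which the ratios $t^{(i)}_1/t^{(i)}_2$ are distinct. A linear combination of the $t$-derivatives of $\Phi$ has the form $\sum_iL_i(x)/\omega_x(t^{(i)})$, where the $L_i$ are linear forms. It is analytic and homogeneous in $x$, and $R_t$ is transverse to rays from the origin. So if it vanishes to infinite order along $R_t$ at a point, it vanishes identically. Square roots of pairwise non-proportional linear forms are linearly independent over $\R(x_1,x_2)$. Hence every $L_i$ is zero, and the combination is trivial. Thus $\Omega=U$, and Theorem \ref{t1} applies. \hfill$\Box$

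\section{Appendix: Proof of Lemma \ref{mult}}

We may assume that $\rho$ is small.

\medskip
(a) Fix an integer $N\ge1/\omega$ and rescale $J$ to $[0,1]$. Replace each $\phi_i$ by its Taylor polynomial of degree $N$, with the coefficients rounded to multiples of $\rho$. The resulting polynomials $P_i$ lie in a fixed bounded set, and $P_i=\phi_i+O(\rho)$. Transfer $\sigma$ to the grid $\rho\Z^{N+1}$ of coefficients. Each dyadic cube of side $2^h\rho$, $h\ge0$, has mass $O(2^hA\rho)$. Choose $L\asymp A\rho$ exceeding every atom.

Order the atoms so that those in each dyadic cube are consecutive. In this order, lay half-open intervals end to end on the real line, with lengths equal to the masses of the atoms. For $z\in[0,L)$, let $F_z$ be the set of polynomials whose interval meets $z+L\Z$. Then
$$
\sigma=\int_0^L\sum_{P\in F_z}\delta_P\,dz,
$$
and $F_z$ has $O(2^h)$ elements in each dyadic cube of side $2^h\rho$. As $F_z$ also lies on the grid, it satisfies the hypothesis of Theorem Z with $\delta$ a small constant multiple of $\rho$.

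Let $C$ be a large constant and put $\mathcal M(x,y):=\sigma\{j:|P_j(x)-y|\le C\rho\}$. A vertical $C\rho$-neighborhood of a graph is covered by $O(1)$ fixed vertical translates of its $\delta$-neighborhood. So H\"older's inequality in $z$ and Theorem Z give
$$
\iint\mathcal M^{1+1/N}\ \ll\ L^{1/N}\rho^{1-\ve/(2N)}\int_0^L\#F_z\,dz\ \ll\ (A\rho)^{1/N}\rho^{1-\ve/(2N)}\|\sigma\|.
$$
Let $\mathcal M_i(x)$ be the left side of (\ref{m}). It is at most $\mathcal M(x,y)$ whenever $|y-P_i(x)|\le\rho$. Therefore
$$
2\rho\sum_i\sigma_i\int_0^1\mathcal M_i(x)^{1/N}dx\ \le\ \iint\mathcal M^{1+1/N}.
$$
Markov's inequality proves (a) with $\gamma=\ve/(2N)$.

\medskip
(b) Divide $[0,1]$ into equal intervals $J$ with $\frac12\rho^{\ve/(2k)}\le|J|\le\rho^{\ve/(2k)}$. By (\ref{remez}), the hypothesis of (a) holds on each of them with $O(A\rho^{-\ve/2})$ in place of $A$. Apply (a) with $\ve/4$ in place of $\ve$, and sum over $J$. \hfill$\Box$

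\end{document}
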